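\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}

\title{Generic Conservative Random Diffeomorphisms Are Nonuniformly Hyperbolic}
\author{Claude}
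\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that on every closed manifold of dimension at least two, a $C^\infty$ open and dense set of IID random systems generated by three volume preserving diffeomorphisms, with variable weights, has distinct and nonzero Lyapunov exponents. For two generators and prescribed weights we show that the exponents are generically distinct and continuous, in both the volume preserving and the symplectic category. In particular, a generic pair of symplectic or Hamiltonian diffeomorphisms is nonuniformly hyperbolic.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview of the main results.}
Pesin theory describes conservative systems without zero Lyapunov exponents, and it is natural to ask whether these systems are typical. For a single smooth diffeomorphism, KAM theory shows that they are not. In this paper we show that they are typical as soon as one chooses at random among a few diffeomorphisms.

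Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $\Omega$ be a volume form or a symplectic form on $M$. Write $\Diff^r_\Omega(M)$ for the $C^r$ diffeomorphisms preserving $\Omega$. A tuple $f=(f_1,\dots,f_m)$ and a probability vector $p$ define a random system, in which $f_i$ is applied with probability $p_i$, independently at each step. Its Lyapunov exponents are denoted $\lambda_1\ge\dots\ge\lambda_d$. Let $\Delta_m$ be the set of positive probability vectors.

\begin{theorem}\label{ThHyp}
Let $\Omega$ be a volume form and $m\ge3$. For a $C^1$ open and $C^\infty$ dense set of $(f,p)\in\Diff^\infty_\Omega(M)^m\times\Delta_m$, volume is ergodic and its $d$ Lyapunov exponents are distinct and nonzero.
\end{theorem}

To separate the exponents, two generators suffice and the weights need not be varied. We may also use any random walk on the group. A measure $\mu$ on the free group $F_m$ and a tuple $f$ define a random system through the homomorphism $\gamma\mapsto f_\gamma$. A probability measure on $M$ is \emph{invariant} if every $f_i$ preserves it.

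\begin{theorem}\label{ThSimple}
Let $\Omega$ be a volume form or a symplectic form, let $m\ge2$, and let $\mu$ be a finitely supported probability measure whose support generates $F_m$. There is an open set $\mathcal U\subset\Diff^1_\Omega(M)^m$, containing a $C^\infty$ dense set of smooth tuples, such that:
\begin{enumerate}
\item[(a)] if $f\in\mathcal U$, then $\lambda_1>\dots>\lambda_d$ for every ergodic invariant measure, and hence at volume almost every point;
\item[(b)] the integrals $\int\lambda_j\,d\nu$ depend continuously on $f\in\mathcal U$ and the invariant measure $\nu$, for the $C^1$ and weak* topologies.
\end{enumerate}
In the symplectic case, density also holds among tuples of Hamiltonian diffeomorphisms.
\end{theorem}

\begin{corollary}\label{CrSymp}
Suppose that $\Omega$ is symplectic, or that $d$ is even and $\mu$ is symmetric. Then for $f\in\mathcal U$ no invariant measure has a zero exponent.
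\end{corollary}

When $d$ is odd and $\mu$ is symmetric, the middle exponent of an invariant measure always vanishes. Thus Theorem \ref{ThSimple} gives the smallest possible number of zero exponents for symmetric walks.

The link between the two theorems is a uniform version of simplicity. Let $\Omega$ be the volume form of a Riemannian metric. We say that $(f,p)$ has \emph{uniform gaps} if there is $N$ such that for all $x\in M$, $1\le j<d$ and all $j$-planes $E\subset T_xM$,
\begin{equation}\label{Gap}
\E\left[2\ln\det(D_xf_w|E)-\ln\|\wedge^{j-1}D_xf_w\|-\ln\|\wedge^{j+1}D_xf_w\|\right]>0 .
\end{equation}
Here $w$ is a random word of length $N$ with law $p^N$, and $\det(A|E)$ is the factor by which $A$ multiplies $j$-dimensional volume on $E$.

\begin{theorem}\label{ThGap}
For $m\ge2$ and every $p\in\Delta_m$, the tuples with uniform gaps are $C^1$ open and $C^\infty$ dense in $\Diff^\infty_\Omega(M)^m$.
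\end{theorem}

The norms in \eqref{Gap} are at least $1$, so uniform gaps imply expansion on average on planes of every dimension. Theorem \ref{ThGap} therefore strengthens the genericity conjecture of Dolgopyat and Krikorian \cite{DK}, stated for pairs in \cite{DD}, in the smooth category.

\begin{remark}
We do not prove Theorem \ref{ThHyp} for $m=2$ or for prescribed weights when $d\ge3$. In those cases Theorem \ref{ThSimple} leaves at most one zero exponent.
\end{remark}

\subsection{Related results}
\subsubsection{Expansion and gaps}
DeWitt and Dolgopyat \cite{DD} obtained an essential spectral gap from coexpansion on average. With Zhang \cite{DDZ}, they deduced ergodicity and exponential mixing from a gap condition in codimension one. Conditions of the same kind underlie the classification of stationary measures by Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} and by B\'enard and Zhang \cite{BZ}.

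\subsubsection{Generic dynamics}
Expansion on average is weak* dense among driving measures \cite{Po,ES}, and so is simplicity of the spectrum \cite{Hol}. In these results the perturbation may enlarge the support. For a fixed number of generators, Obata and Poletti \cite{OP} showed that the integrated top exponent is positive on a $C^1$ open and $C^1$ dense set of surface systems. Barrientos and Malicet \cite{BM} obtained nonzero extremal exponents generically among ergodic systems. For perturbations of rotations, all the exponents were computed to leading order in \cite{DK}.

For a single diffeomorphism, all exponents can vanish on a set of positive volume throughout a $C^\infty$ open set \cite{Xia}, and the exponents are discontinuous in the $C^1$ topology \cite{Bo}. The removal of a zero exponent by a second order effect goes back to \cite{SW,BB}, in the presence of a dominated splitting. We assume no such splitting.

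\subsection{Comments on the proof}
Simplicity follows from Zariski density of the derivative cocycle. This principle is due to Guivarc'h--Raugi \cite{GR} and Gol'dsheid--Margulis \cite{GM}; for cocycles see Bader--Furman \cite{BF}. We prove the version that we need in Section \ref{ScZar}. The difficulty is that the invariant structures to be excluded are only measurable, and the invariant measure is unknown.

We perturb the tuple by independent random bumps at all scales, in the spirit of the prevalence arguments of Kaloshin--Hunt \cite{KH} and Tsujii \cite{Ts}. In Section \ref{ScRandom} we show that from every starting point, most paths meet many bumps exactly once. Resampling these bumps excludes invariant structures when the top exponent is positive. When all exponents vanish, we show that the graph of an invariant structure would carry an absolutely continuous measure. Both arguments are in Section \ref{ScMain}.

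To remove the last zero exponent one would like to differentiate it in the maps, but it is not known to be differentiable. It is, however, analytic in the weights, as in the work of Peres \cite{Pe}. In Section \ref{ScZero} we continue the identity $\lambda_j=0$ to a face of the simplex where $p_3=0$. The second Taylor coefficient there involves only two applications of $f_3$, and we can show directly that it does not vanish identically.

\section{Background}
\subsection{Associated bundles}
Let $G$ be $\mathrm{SL}_d(\R)$ or $\mathrm{Sp}_d(\R)$, according to $\Omega$. A finite dimensional representation of $G$ defines a vector bundle over $M$, on which derivatives of maps in $\Diff^1_\Omega(M)$ act. We give it a smooth metric. The letter $V$ always denotes a \emph{nontrivial irreducible} representation, and $V_M$ its bundle. There are countably many such $V$. The top exponent of $V_M$ is the highest weight of $V$ evaluated on $(\lambda_1,\dots,\lambda_d)$. It is nonnegative, and it is positive if $\lambda_1>0$.

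Let $V_j=\wedge^j\R^d$ for $1\le j<d$ in the volume case. In the symplectic case, let $V_j$ be the span of the isotropic $j$-vectors, for $1\le j\le d/2$. Its top exponent is $L_j=\lambda_1+\dots+\lambda_j$.

For a stationary measure $\hat\nu$ on $\PP(V_M)$, let $\chi(\hat\nu)$ be the mean of $\ln(\|Df_\gamma v\|/\|v\|)$ over one step. By Furstenberg's formula, the integrated top exponent of a stationary measure $\nu$ on $M$ is the maximum of $\chi$ over its stationary lifts. If $\hat\nu$ is ergodic, $\chi(\hat\nu)$ is one of the exponents of $V_M$.

\subsection{Quoted results}
\begin{theorem}[Ledrappier \cite{Le}]\label{ThLed}
Let $T$ be an invertible probability preserving map, and let $\mathcal A$ be a $\sigma$-algebra with $T^{-1}\mathcal A\subset\mathcal A$ whose iterates generate. Consider an $\mathcal A$-measurable linear cocycle, bounded together with its inverse, all of whose exponents coincide. Then every invariant lift of the base measure to the projective bundle has $\mathcal A$-measurable conditional measures.
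\end{theorem}

\begin{theorem}\label{ThQuoted}
Consider a finitely supported measure on $\Diff^\infty_\Omega(M)$, where $\Omega$ is a volume form.
\begin{enumerate}
\item[(a)] \cite{Cr,AV} A stationary measure whose exponents all vanish is preserved by each map in the support.
\item[(b)] \cite[Thm.~1.1.5]{BEFR} Suppose that for each $1\le j<d$ there is $N$ such that $\E\ln\det(D_xf_w|E)>0$ for all $x$ and all $j$-planes $E$, where $|w|=N$. Then every stationary measure is preserved by each map in the support.
\item[(c)] \cite[Thm.~1.2]{DDZ} Suppose that for some $N$, all $x$ and all hyperplanes $E$,
\[\E\left[\ln\|(D_xf_w|E)^{-1}\|^{-1}+\ln\det(D_xf_w|E)\right]>0.\]
Then volume is ergodic.
\end{enumerate}
\end{theorem}

Theorem \ref{ThQuoted} is not needed for Theorem \ref{ThSimple} or Corollary \ref{CrSymp}.

\section{Zariski density}\label{ScZar}
In this section the random system is finitely supported, and $\nu$ is invariant and ergodic under the group generated by the support. We call $\nu$ \emph{Zariski dense} if no $V_M$ has a $\nu$-measurable equivariant line field.

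If $\nu$ is Zariski dense, then every measurable equivariant field of subspaces, in any associated bundle, consists of $G$-invariant subspaces. Indeed, its top exterior power is an equivariant line, whose projection to each nontrivial irreducible summand must vanish.

\begin{lemma}\label{LmZar}
Let $\nu$ be Zariski dense. Then (a) $\lambda_1>\dots>\lambda_d$, and (b) for every stationary lift $\hat\nu$ of $\nu$ to $\PP(V_M)$, $\chi(\hat\nu)$ is the top exponent of $V_M$.
\end{lemma}
\begin{proof}
(b) We follow \cite{FK}. We may assume that $\hat\nu$ is ergodic. The vectors at $x$ that almost surely grow at rate at most $\chi(\hat\nu)$ form a nonzero equivariant subspace. This subspace is $G$-invariant, so it is the whole fiber.

(a) We work on the two-sided skew product, where the past $\omega^-$, the future $\omega^+$ and the point $x$ are independent. Suppose that $j$ is the least index with $\lambda_j=\lambda_{j+1}$. In the symplectic case $j\le d/2$. Take $V=V_j$. Let $W=W(\omega^-,x)$ be the top Oseledets space of $V_x$, and let $S=S(\omega^+,x)$ be the sum of the others.

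We have $W=(\wedge^{j-1}U)\wedge E$, where $E\subset T_xM$ is the Oseledets space of $\lambda_j$ and $U$ is the sum of the faster ones. Hence $\dim W\ge2$, and $\PP(W_\C)$ lies in the variety $X_x$ of complex $j$-planes (isotropic ones in the symplectic case). This variety is the orbit of the highest weight line. By the Borel fixed point theorem, it is contained in every nonempty $G$-invariant subvariety of the complexification of $\PP(V_x)$.

Choose an invariant lift of the base measure to the bundle $\PP(W)$, with conditional measures $\sigma$. Let $\pi\colon W\to V_x/S$ be the natural isomorphism. Theorem \ref{ThLed}, applied to the inverse cocycle on $W$, shows that $\sigma$ depends only on $(\omega^-,x)$. Applied to the cocycle on $V_x/S$, it shows that $\pi_*\sigma$ depends only on $(\omega^+,x)$.

We attach to $\sigma$ a nonempty proper subvariety $Z(\sigma)\subset\PP(W_\C)$, defined over $\R$ and natural under linear isomorphisms. If $\sigma$ charges a proper subspace, take the charged subspaces of least dimension, keep the finitely many of greatest mass, and complexify their union. Otherwise the function $Q\mapsto\int\ln Q(u)\,d\sigma(u)$ is proper and strictly geodesically convex on unimodular positive quadratic forms (cf.~\cite{Ty}). In this case take the complex null quadric of its minimizer.

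By ergodicity, there is $N$ such that $Z(\sigma)$ almost surely lies in a hypersurface of degree $N$. Let $I(\omega^+,x)\ne0$ be the space of forms of degree $N$ on $V_x$ that factor through $V_x/S$ and vanish on $Z(\pi_*\sigma)$. Let $I_x$ be the smallest subspace containing $I(\omega^+,x)$ for almost every $\omega^+$. Each map $g$ in the support satisfies $Dg\,I_x\supset I_{gx}$, and equality holds because $\nu$ is invariant. Thus $I_x$ is $G$-invariant.

By Fubini's theorem, the common zero set of $I_x$ contains $Z(\sigma)$ for almost every past. It is therefore nonempty, and so it contains $X_x\supset\PP(W_\C)$. But a nonzero element of $I(\omega^+,x)$ does not vanish identically on $W$. This is a contradiction.
\end{proof}

\begin{proposition}\label{PrOpen}
Suppose that every ergodic invariant measure of $f$ is Zariski dense. Then conclusions (a) and (b) of Theorem \ref{ThSimple} hold on a $C^1$ neighborhood of $f$.
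\end{proposition}
\begin{proof}
Write $L_j(f',\nu)$ for the integrated sums of exponents. Consider the pairs $(f',\hat\nu)$, where $\hat\nu$ is stationary on $\PP((V_j)_M)$ and its projection $\nu$ is invariant. They form a closed set, on which $\chi$ is continuous. Lemma \ref{LmZar}(b) and ergodic decomposition give
\begin{equation}\label{AllTop}
\chi(\hat\nu)=L_j(f',\nu)\quad\text{for all such }\hat\nu
\end{equation}
when $f'=f$. By Furstenberg's formula and compactness, $L_j$ is continuous at every $(f',\nu)$ for which $f'$ satisfies \eqref{AllTop}.

Lemma \ref{LmZar}(a) and compactness now give $\kappa>0$ and a neighborhood of $f$ on which $\int(\lambda_i-\lambda_{i+1})\,d\nu>\kappa$ for all $i$ and all invariant $\nu$. Shrinking it, we also have $\chi(\hat\nu)>L_j(f',\nu)-\kappa$ for all $\hat\nu$ as above. For ergodic measures, the second exponent of $V_j$ is less than $L_j-\kappa$. Hence \eqref{AllTop} holds throughout the neighborhood.
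\end{proof}

\section{Random perturbations}\label{ScRandom}
\subsection{The construction}
Fix a smooth tuple $f^*$ and a finite atlas in which $\Omega$ is standard. Let $\mathfrak a$ be the space of affine vector fields on $\R^d$ preserving the standard form, and let $D=\dim\mathfrak a$. For each \emph{level} $\ell\ge\ell_0$ put
\[\delta_\ell=2^{-\ell},\qquad a_\ell=2^{-\ell^2},\]
and choose a maximal $\delta_\ell$-separated set of \emph{centers} $o\in M$.

Given $b\in\mathfrak a$, view it in a chart centered at $o$. Multiply its potential (a Hamiltonian or a $(d-2)$-form) by a bump function equal to $1$ on $B(o,2\delta_\ell)$ and supported in $B(o,3\delta_\ell)$. Let $h_{\ell,o,b}$ be the time $a_\ell$ map of the resulting field.

Let $\theta=(b_{i,\ell,o})$ be independent, with a fixed smooth density supported in the unit ball of $\mathfrak a$. Let $\Theta_i$ be the composition of all the maps $h_{\ell,o,b_{i,\ell,o}}$ in a fixed order, with higher levels applied first. Set
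\[f_i=f_i^*\circ\Theta_i .\]
Since $a_\ell$ decays faster than every power of $\delta_\ell$, the composition converges in $C^\infty$, and $\Theta_i\to\mathrm{Id}$ uniformly in $\theta$ as $\ell_0\to\infty$. For large $\ell_0$, the factors of level at least $\ell$ together move points by less than $\delta_\ell/2$. This gives the following properties for every $\theta$.
\begin{enumerate}
\item[(P1)] The partial derivatives of $f_i^{\pm1}$ of any fixed order, in the point and the parameters, are uniformly bounded. Changing the parameters of level $\ell$ moves $f_i$ by $o(\delta_\ell)$ in $C^0$.
\item[(P2)] If $d(y,o)>4\delta_\ell$, the germ of $f_i$ at $y$ does not depend on $b_{i,\ell,o}$.
\item[(P3)] If $d(y,o)\le\delta_\ell$, then $b_{i,\ell,o}\mapsto(f_iy,D_yf_i)$ is an embedding into the $D$-dimensional manifold of $\Omega$-preserving $1$-jets at $y$. Its derivative has conorm at least $a_\ell/C$. So, given the other parameters, this jet has density at most $Ca_\ell^{-D}$.
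\end{enumerate}
Let $\Lambda\ge2$ be a Lipschitz constant for all the $f_i^{\pm1}$. In this section and the next, ``almost surely'' refers to $\theta$.

\subsection{No point is nearly fixed by two independent words}
\begin{lemma}\label{LmLoops}
Almost surely there is $C$ such that for all $s\ge1$, all $y\in M$ and all noncommuting $u,v\in F_m$ of length at most $s$,
\[\max\{d(f_uy,y),d(f_vy,y)\}\ge\exp(-\exp(C^s)).\]
\end{lemma}
\begin{proof}
Consider finite connected oriented graphs with edges labelled by $1,\dots,m$. Such a graph is \emph{folded} if no two edges with the same label have the same origin or the same end \cite{St}. An \emph{$\eta$-realization} assigns to each vertex $v$ a point $y_v$, so that $d(f_iy_v,y_{v'})\le\eta$ for each edge $v\to v'$ labelled $i$. A fold identifies two offending edges. It multiplies the error of a realization by at most a constant, and it preserves the subgroup of $F_m$ read along loops. For a folded graph, the rank of this subgroup is the first Betti number.

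Let $t$ be large, and put $t_E=t^{4^E}$ and $\eta_E=e^{-t_E}$. Suppose that some folded graph with $E$ edges and rank at least $2$ has an $\eta_E$-realization, and take $E$ minimal. The rank is exactly $2$, since otherwise we could delete an edge. So there are $E-1$ vertices.

The origins of two edges with the same label are more than $\eta_{E-1}^2$ apart. Otherwise we identify them and fold. This gives a folded graph of rank at least $2$ with fewer edges, realized with error $C^E\eta_{E-1}^2\le\eta_{E-1}$, contrary to minimality.

Move the points to an $\eta_E$-net, and choose $\ell\le Ct_{E-1}$ with $20\delta_\ell\le\eta_{E-1}^2$. By (P2) and (P3), each edge has a parameter of level $\ell$ that controls it and affects no other edge. For a fixed graph and fixed net points, the probability of a $C\eta_E$-realization is thus at most $(Ca_\ell^{-D}\eta_E^d)^E$. There are at most $(CE)^{CE}$ graphs and $(C\eta_E^{-d})^{E-1}$ choices of points. The total probability is at most
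\[\sum_{E\ge2}\exp\left(CEt_{E-1}^2-d\,t_{E-1}^4\right),\]
which tends to $0$ as $t\to\infty$. So almost surely no such graph exists for some $t$. To conclude, fold the wedge of two circles labelled by $u$ and $v$, realized along the two orbits of $y$.
\end{proof}

\subsection{Isolated visits}
From here to the end of Section \ref{ScZero}, the letter $w$ denotes a word in positive letters. Fix $0<\beta\le1/m$, and let $\cP$ be the set of probability vectors with $p_1,p_2\ge\beta$. Let $\cP_n$ be a $(mn)^{-1}$-net in $\cP$. Moving $p\in\cP$ slightly towards the uniform vector, we find $p'\in\cP_n$ with $p'_i\ge(1-1/n)p_i$. Then $p^n\le4(p')^n$. So upper bounds for words of length $n$ need only be proved for polynomially many $p$.

For an increasing function $H$, call $f$ \emph{$H$-diffuse} if there are $C,c>0$ such that
\begin{equation}\label{Diffuse}
p^s\{w: d(f_wy,z)\le e^{-H(s)}\}\le Ce^{-cs}\qquad(s\ge1,\ y,z\in M,\ p\in\cP).
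\end{equation}
Almost surely this holds with $H(s)=\exp(C^s)$ for some $C$. Indeed, fix a word $w_1$ in the set above. By Lemma \ref{LmLoops}, the elements $w_1^{-1}w$, for $w$ in this set, commute. They lie in a cyclic group, so there are at most $4s+1$ of them, and each word has probability at most $(1-\beta)^s$.

Given $x$ and words $w^1,\dots,w^q$ of length $n$, let $x^k_t$ be the image of $x$ after $t$ steps of $w^k$, for $0\le t<n$. The index $(k,t)$ is \emph{$\delta$-isolated} if $x^k_t$ is at distance more than $5\delta$ from the points with all other indices.

\begin{lemma}\label{LmIso}
Suppose that $f$ is $H$-diffuse and satisfies the conclusion of Lemma \ref{LmLoops}. Put $s_n=\lceil(4/c)\ln n\rceil$, with $c$ from \eqref{Diffuse}. For all $q$ and $\gamma>0$ there is $c'>0$ such that the following holds for large $n$. Let $6\Lambda^{s_n}\delta\le e^{-H(s_n)}$, and compute orbits with any tuple that is $\delta$-close to $f$ in $C^0$. Then for all $x$ and $p\in\cP$, with $(p^n)^q$-probability at least $1-e^{-c'n}$, all but $\gamma n$ indices are $\delta$-isolated.
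\end{lemma}
\begin{proof}
Order the indices lexicographically. Call an index \emph{old} if its point is within $5\delta$ of an earlier point. The remaining points are $5\delta$-separated, so the number of nonisolated indices is at most a constant times the number of old ones. It suffices to bound the latter by $O(\gamma n)$. We ignore the $o(n)$ indices with $t<s_n$. The point of an old index $(k,t)$ is close to one of the following:
\begin{enumerate}
\item[(i)] a point with index at most $(k,t-s_n)$, in which case we set $s=s_n$;
\item[(ii)] the point $x^k_{t-s}$, with $L\le s<s_n$;
\item[(iii)] the point $x^k_{t-s}$, with $s<L$.
\end{enumerate}
Here $L$ is a large constant.

Orbit segments of length at most $s_n$ stay within $\Lambda^{s_n}\delta$ of orbits of $f$. So by \eqref{Diffuse}, each event (i) or (ii) has probability at most $Ce^{-cs/2}$, given the letters up to $(k,t-s)$. Suppose that there are $\gamma n$ indices of these two types. Choosing greedily from the last one, we find disjoint intervals $(t-s,t]$ of total length at least $\gamma n$ on which such events occur. Summing over families of intervals, we see that this has probability at most
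\[e^{-c\gamma n/4}\Big(1+\sum_{s\ge L}Ce^{-cs/4}\Big)^{qn}\le e^{-c\gamma n/8},\]
if $L$ is large enough.

For type (iii), cut the words into blocks of a constant length $L'\gg L$. Suppose that a block contains two indices of this type, at times $t$ and $t'\ge t+\sqrt{L'}$. Let $u,u'$ be the corresponding short words, and let $v$ be the word read from $t$ to $t'$. Then $f_u$ and $f_{v^{-1}u'v}$ move $x^k_t$ by $O_{L'}(\delta)$. For large $n$, Lemma \ref{LmLoops} forces $u$ and $v^{-1}u'v$ to commute.

A maximal cyclic subgroup of $F_m$ is its own normalizer. So, given $u$ and $u'$, the word $v$ lies in a single coset of a cyclic group, which leaves at most $4L'+1$ choices. The probability that a block contains such a subword is at most $L'm^{2L}(4L'+1)(1-\beta)^{\sqrt{L'}}$, which is small for large $L'$. These events are independent for different blocks. By the Chernoff bound there are at most $\gamma n$ indices of type (iii), except with exponentially small probability.
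\end{proof}

Isolated visits can be resampled independently. Fix $\ell$, $x$, words $w^k$, times $t_k$ and centers $o_k$ of level $\ell$, for $1\le k\le q$. Let $b_k$ be the parameter at $o_k$ of the map applied at $x^k_{t_k}$, and let $J_k$ be the $1$-jet of that map at $x^k_{t_k}$. Let $f^0$ be the tuple obtained by setting all the $b_k$ to zero. Let $\mathcal I$ be the event that each $(k,t_k)$ is $\delta_\ell$-isolated and $d(x^k_{t_k},o_k)\le\delta_\ell$.

By (P2), on $\mathcal I$ all steps other than the $q$ marked ones agree with $f^0$, together with their derivatives. In particular, $f^0$ determines the points $x^k_{t_k}$. Moreover $J_k$ does not depend on $b_{k'}$ for $k'\ne k$. Hence (P3) gives
\begin{equation}\label{Resample}
\PP\left(\mathcal I\text{ and }J_k\in B_k\text{ for all }k\mid\text{the other parameters}\right)\le\prod_k Ca_\ell^{-D}\vol(B_k)
\end{equation}
for any sets of jets $B_k$ determined by $f^0$. Summing over the times and centers costs a factor $(Cn\delta_\ell^{-d})^q$.

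\begin{proposition}\label{PrIso}
Let $\ell(n)=\lceil n^{1/4}\rceil$. Almost surely, for all $q$ and $\gamma>0$ there is $c>0$ such that the following holds for large $n$, and continues to hold after any change of the parameters of level $\ell(n)$. For all $x$ and $p\in\cP$, with $(p^n)^q$-probability at least $1-e^{-cn}$, all but $\gamma n$ indices are $\delta_{\ell(n)}$-isolated.
\end{proposition}
\begin{proof}
Call a deterministic increasing sequence $\ell(n)\ge n^{1/4}$ \emph{admissible} if, almost surely, $f$ is $H$-diffuse for some $H$ with $H(K\ln n)\le\ell(n)/2$ for every $K$ and all large $n$. By Lemma \ref{LmIso} and (P1), the conclusion holds for every admissible sequence.

We claim that if $\ell$ is admissible, then $f$ is almost surely $H'$-diffuse with $H'(n)=(n+\ell(n))^3$. Put $r=e^{-H'(n)}$. Let $Q(y,z,p)$ be the $(p^n)^3$-measure of the triples of words such that each path from $y$ has an isolated index and ends in $B(z,3r)$. The steps after a marked step preserve volume, so \eqref{Resample} applies with $\vol(B_k)\le Cr^d$. Thus $\E Q\le r^{3d}e^{C(n+\ell^2)}$.

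Sum over $y$ in a $\Lambda^{-n}r$-net, $z$ in an $r$-net and $p\in\cP_n$. The sum has expectation at most $r^de^{C(n+\ell^2)}\le e^{-2n}$. By Borel--Cantelli, almost surely all these values of $Q$ are at most $e^{-n}$ for large $n$. Hence for all $y$, $z$ and $p\in\cP$,
\[p^n\{w:d(f_wy,z)\le r\}\le4(e^{-n}+e^{-cn})^{1/3},\]
which proves the claim.

Starting from $H(s)=\exp(C^s)$ and using the claim three times, we find successively that the following sequences, rounded up, are admissible:
\[\exp\exp((\ln n)^2),\qquad e^n,\qquad\exp((\ln n)^2),\qquad n^{1/4}.\qedhere\]
\end{proof}

From now on, words of length $n$ are studied at level $\ell=\lceil n^{1/4}\rceil$. At this level, both $a_\ell^{-1}$ and the number of parameters are $e^{o(n)}$.

\section{Main estimates}\label{ScMain}
\subsection{Every vector grows at the top rate}
\begin{proposition}\label{PrTop}
Almost surely, for every $V$ and every $p$ with $p_1,p_2>0$,
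\begin{equation}\label{Top}
\lim_{n\to\infty}\ \sup_{x,\ v\in V_x,\ \|v\|=1}\ \frac1n\int\ln\frac{\|D_xf_w\|_V}{\|D_xf_wv\|}\,dp^n(w)=0 .
\end{equation}
Consequently, if $\hat\nu$ is stationary on $\PP(V_M)$, then $\chi(\hat\nu)$ is the integrated top exponent of its projection.
\end{proposition}
\begin{proof}
For each bounded subset of $G$ there are $C,\kappa>0$ such that, within this subset,
\begin{equation}\label{Remez}
\vol\{A:\|RAv\|\le r\|R\|\|v\|\}\le Cr^\kappa
\end{equation}
for all nonzero $R\in\operatorname{End}V$ and $v\in V$. To see this, use local coordinates given by products of unipotent one parameter subgroups. In these coordinates $A\mapsto RAv$ is a polynomial of bounded degree. It is nonzero by irreducibility, and uniformly so for $\|R\|=\|v\|=1$ by compactness. Now apply the Remez inequality.

Fix rational $\beta,\tau>0$. Call $w$ \emph{bad} for $(x,v)$ if $\|D_xf_wv\|\le e^{-\tau n}\|D_xf_w\|_V$. The integrand in \eqref{Top} is $O(n)$, so it suffices to show that the probability of a bad word tends to zero uniformly. At the cost of a factor $2$ in the definition of bad, we may take $(x,v)$ in a net of size $e^{C_0n}$. We may also take $p\in\cP_n$.

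Let $Q(x,v,p)$ be the measure of the $q$-tuples of bad words in which each $w^k$ has an isolated time $t_k\le\gamma n$. In the setting of \eqref{Resample}, let $v_k$ be the image of $v$ at time $t_k$. Let $R_k(y)$ be the derivative at $y$ of the part of $w^k$ after the marked step. Both are determined by $f^0$. If $\gamma$ is small compared with $\tau$, then badness places $J_k$ in the set of bounded jets
\[B_k=\{(y,A):\|R_k(y)Av_k\|\le e^{-\tau n/2}\|R_k(y)\|\|v_k\|\}.\]
By \eqref{Remez} and \eqref{Resample}, $\E Q\le e^{-q\kappa\tau n/2+o(n)}$. Choose $q$ with $q\kappa\tau/2>C_0+2$. Then almost surely $Q\le e^{-n}$ on the whole net, for large $n$. By Proposition \ref{PrIso}, the probability of a bad word is at most $4(e^{-n}+e^{-cn})^{1/q}$.
\end{proof}

\subsection{Vanishing exponents}
Let $p^0=(\frac12,\frac12,0,\dots,0)$.

\begin{proposition}\label{PrZero}
Almost surely, no ergodic $(f_1,f_2)$-invariant measure $\nu$ whose exponents for $p^0$ all vanish has an equivariant line field in any $V_M$.
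\end{proposition}
\begin{proof}
\noindent\textbf{Step 0.} Fix $V$, and let $Y=\PP(V_M)$. The $1$-jets of $\Omega$-preserving vector fields at $x$ define tangent vectors to $Y$ at each point over $x$. Some of these are nonzero and vertical, because $G$ has no fixed point in $\PP(V)$. So $Y$ has a finite smooth partition of unity such that, near the support of each member $\zeta$, there is a smooth map $\Phi$ to $(0,1)^{d+1}\subset\mathbb T^{d+1}$ with two properties. Its first $d$ coordinates are a chart on $M$, and $D\Phi$ maps the tangent vectors just described onto $\R^{d+1}$.

Let $\xi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $n_0\le n$ be powers of $2$. For a path of length $n$, let $A_t$ be the derivative of its last $t$ steps. Using Hilbert--Schmidt norms, set
\[\Xi_n=\prod_{n_0\le2^i\le n}\xi\Big(e^{-\eps2^i}\sum_{t\le2^i}\|A_t^{-1}\|^2\Big).\]
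For $z\in Y$ and $k\in\mathbb Z^{d+1}$, consider paths starting at the base point of $z$, and put
\[S_n(z,k)=\int\Xi_n\,\zeta(f_wz)\,e^{-2\pi ik\cdot\Phi(f_wz)}\,d(p^0)^n(w).\]

On the support of $\Xi_n$, the derivative of every segment of the path has norm at most $e^{C\eps n}$, and so does its inverse. It follows that all partial derivatives of order at most $J$ of the path, of $f_wz$ and of $\Xi_n$, with respect to $z$ and $\theta$, are at most $e^{C_J\eps n}$ there, for large $n$. Indeed, each higher derivative solves the linearized recursion with a forcing term that is polynomial in the lower ones, so the bound follows from (P1) by induction on the order.

\noindent\textbf{Step 1.} Fix a rational $c>0$. Let $\mathcal A_n$ be the event that, for all $x$ and all values of the parameters of level $\ell$, a pair of words with law $(p^0)^n$ has an isolated index with probability at least $1-e^{-cn}$. This event does not depend on level $\ell$. Let $\alpha>0$ and $R=R_n=e^{\alpha n}$. We claim that if $\eps$ is small in terms of $\alpha$ and $c$, then for large $n$,
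\begin{equation}\label{Second}
\E\left[1_{\mathcal A_n}|S_n(z,k)|^2\right]\le2e^{-cn}\qquad\text{whenever }|k|\ge R^{1/(d+3)},
\end{equation}
where $|k|$ is the maximum norm.

Fix the other levels, and expand the square as an average over pairs $(w,w')$. Each term is an oscillatory integral in the $e^{o(n)}$ parameters of level $\ell$, with phase $\phi=k\cdot(\Phi(f_{w'}z)-\Phi(f_wz))$.

Suppose that the amplitude is nonzero and that the pair has an isolated index. By (P2), the corresponding parameter affects only that step. By (P3), varying it at speed at most one inserts there any infinitesimal $1$-jet of size at most $a_\ell/C$. Transport to the end of the path then yields any $1$-jet of size at most $e^{-C\eps n}$. By the choice of $\Phi$, for a suitable $C_1$ we get
\[g:=e^{C_1\eps n}|\nabla\phi|^2/|k|^2\ge2 .\]

Insert $1=\xi(g)+(1-\xi(g))$ into the integral. The first part lives on pairs with no isolated index, so on $\mathcal A_n$ it contributes at most $e^{-cn}$. In the second part, integrate by parts $J$ times along $\nabla\phi/|\nabla\phi|^2$. Each partial derivative of order at most $J$ of the density of the parameters has $L^1$ norm $O_J(1)$. So this part is at most $e^{C_J\eps n}|k|^{-J}$. Choose $J$ with $J\alpha/(d+3)\ge2c$, and then $\eps\le c/C_J$. This proves \eqref{Second}.

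\noindent\textbf{Step 2.} For $|k|\le R^2$ and small $\eps$, the function $S_n(\cdot,k)$ is $R^3$-Lipschitz. Apply Chebyshev's inequality to each such $k$ and each $z$ in an $R^{-2d-7}$-net. On $\mathcal A_n$, outside an event of probability $R^{C_2}e^{-cn}$, we obtain
\begin{equation}\label{Decay}
|S_n(z,k)|\le R^{-2d-3}\qquad\text{for all }z\in Y\text{ and }R^{1/(d+3)}\le|k|\le R^2 .
\end{equation}
Here $C_2$ depends only on $d$ and $\dim Y$. Take $\alpha=c/(2C_2)$. By Proposition \ref{PrIso}, almost surely there is $c$ such that $\mathcal A_n$ holds for large $n$. By Borel--Cantelli, almost surely there are therefore $\alpha,\eps>0$ such that \eqref{Decay} holds for every $\zeta$, every $n_0$ and all large $n$.

\noindent\textbf{Step 3.} Fix such a $\theta$. Suppose that $\nu$ and a line field as in the statement exist, and let $\hat\nu$ be the invariant lift of $\nu$ to the graph of the line field. Let $\rho_n$ be the law of $\Phi(f_wz)$, with $z$ distributed by $\hat\nu$, weighted by $\Xi_n\zeta(f_wz)$. Its Fourier coefficients are $\int S_n(z,k)\,d\hat\nu(z)$.

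By stationarity, we may regard all these paths as terminal segments of one path with an infinite past. Then $\Xi_n$ decreases with $n$, so $\rho_n$ decreases to a measure $\rho$. Since the exponents vanish, $\|A_t^{-1}\|$ grows subexponentially. Hence $\rho\ne0$ for a large $n_0$ and a suitable $\zeta$.

Let $K_R\ge0$ be the Fej\'er kernel, with coefficients $\prod_i(1-|k_i|/R)_+$. The coefficients of $K_{R^2}-K_R$ are $O(\min(1,|k|/R))$ and vanish for $|k|\ge R^2$. Splitting the Fourier series at $|k|=R^{1/(d+3)}$ and using \eqref{Decay}, we get
\[\|\rho_n*(K_{R^2}-K_R)\|_\infty\le CR^{-1/(d+3)}.\]
Since $R_{2n}=R_n^2$ and $\rho_{2n}\le\rho_n$, it follows that
\[\|\rho_{2n}*K_{R_{2n}}\|_\infty\le\|\rho_n*K_{R_n}\|_\infty+CR_n^{-1/(d+3)}.\]
Thus the functions $\rho*K_{R_n}\le\rho_n*K_{R_n}$ are uniformly bounded, and $\rho$ is absolutely continuous. But $\rho$ is carried by the graph of a measurable function of the first $d$ coordinates, which is a null set. This is a contradiction.
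\end{proof}

\subsection{Good tuples}
Call a smooth tuple \emph{good} if all point stabilizers in $F_m$ are cyclic, \eqref{Top} holds for all $V$ and all $p$ with $p_1,p_2>0$, and no $(f_1,f_2)$-invariant measure has an $(f_1,f_2)$-equivariant line field in any $V_M$.

\begin{proposition}\label{PrGood}
Good tuples are dense in $\Diff^\infty_\Omega(M)^m$.
\end{proposition}
\begin{proof}
Let $f_i=(\Theta_i')^{-1}\circ f_i^*\circ\Theta_i$, where $\Theta'$ is an independent copy of $\Theta$. Given $\Theta'$, this tuple has the form studied above. Given $\Theta$, so does the tuple of inverses. Hence almost surely Lemma \ref{LmLoops} and Propositions \ref{PrTop} and \ref{PrZero} apply to both.

Suppose that $E\subset V_M$ is an equivariant line field over an invariant measure $\nu$, which we may take ergodic. Put $\chi=\frac12\sum_{i=1,2}\int\ln\|Df_i|E\|\,d\nu$. By Proposition \ref{PrZero}, $\lambda_1>0$. So $\chi>0$ by Proposition \ref{PrTop}. As $\nu$ is invariant, the corresponding integral for the inverses is $-\chi$. By Proposition \ref{PrTop} it is also a top exponent, and hence nonnegative. This is a contradiction.
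\end{proof}

\section{Removing the zero exponent}\label{ScZero}
In this section $\Omega$ is a volume form of total mass one. Let $\cF\to M$ be the bundle of complete flags $u=(u_1\subset\dots\subset u_{d-1})$.

\subsection{Uniform gaps}
\begin{proposition}\label{PrGap}
If $f$ is good and $p_1,p_2>0$, then $(f,p)$ has uniform gaps.
\end{proposition}
\begin{proof}
We use the following standard consequence of compactness. If a continuous additive cocycle over $\cF$ has positive mean for every stationary measure, then its expectation at every large time is uniformly positive.

If an ergodic stationary measure on $M$ is preserved by the support, then it is Zariski dense, and it has simple spectrum by Lemma \ref{LmZar}. By Theorem \ref{ThQuoted}(a), every stationary measure therefore has $\lambda_1>0$, and hence $L_j>0$ for $1\le j<d$.

By \eqref{Top}, the cocycle $\sigma_j=\ln\det(Df_w|u_j)$ has mean $L_j$ for every stationary measure on $\cF$. So Theorem \ref{ThQuoted}(b) applies, and all stationary measures on $M$ have simple spectrum. Thus $2\sigma_j-\sigma_{j-1}-\sigma_{j+1}$ has positive mean for every stationary measure, and its expectation at a large time $N$ is at least $cN$. By \eqref{Top}, this expectation differs from \eqref{Gap} by $o(N)$.
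\end{proof}

Conversely, uniform gaps imply simple spectrum for every ergodic stationary measure. Indeed, integrating \eqref{Gap} against a stationary lift and using subadditivity gives $2L_j>L_{j-1}+L_{j+1}$. They also imply ergodicity of volume. This follows from Theorem \ref{ThQuoted}(c), because $\|(A|E)^{-1}\|^{-1}\ge\det(A|E)/\|\wedge^{d-2}A\|$ for a hyperplane $E$.

\subsection{Analyticity in the weights}
Measure the distance between $j$-planes by the sine of their angle in $\wedge^j$. Then
\[\frac{d(AE,AE')}{d(E,E')}\le\frac{\|\wedge^{j-1}A\|\,\|\wedge^{j+1}A\|}{\det(A|E)\det(A|E')}.\]
Under \eqref{Gap}, the logarithm of the right side has uniformly negative mean, so a small power $\alpha$ of it has mean uniformly less than $1$. Put $d_\alpha(u,u')=\sum_jd(u_j,u_j')^\alpha$. Iterating, we find that flags at the same point satisfy
\begin{equation}\label{Contract}
\int d_\alpha(D_xf_wu,D_xf_wu')\,dp^n(w)\le Ce^{-cn}d_\alpha(u,u').
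\end{equation}
The constants can be chosen uniformly near any compact set of $(f,p)$ with uniform gaps.

Let $\cB$ be the Banach space of continuous functions on $\cF$ that are uniformly $d_\alpha$-Lipschitz on the fibers, modulo functions of the base point alone. Its norm is the Lipschitz constant. Write $T_g$ for composition with the action of $g$ on $\cF$, and let $P_p=\sum p_iT_{f_i}$. By \eqref{Contract}, the spectral radius of $P_p$ on $\cB$ is less than $1$.

Fix $1\le j<d$. Let $\varphi(A,u)=\ln\det(A|u_j)-\ln\det(A|u_{j-1})$, let $\varphi_g=\varphi(Dg,\cdot)$, and let $\varphi_p=\sum p_i\varphi_{f_i}$. Let $\fm$ be the measure on $\cF$ that projects to volume and is rotation invariant on the fibers. Since volume is invariant, $l_p=\fm\circ(P_p-1)$ annihilates functions of the base point, so it is a bounded functional on $\cB$. The exponent $\lambda_j$ of volume is the Ces\`aro limit of $\fm(P_p^n\varphi_p)$. Telescoping gives
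\begin{equation}\label{Analytic}
\lambda_j(f,p)=\fm(\varphi_p)+l_p\big((1-P_p)^{-1}\varphi_p\big).
\end{equation}
The Neumann series converges locally uniformly, so $\lambda_j$ is continuous in $(f,p)$ for the $C^1$ topology. For fixed $f$, the right side extends holomorphically to nearby complex $p$ with $\sum p_i=1$. In the same way, $\fm P_p^n$ converges to a stationary measure on $\cF$ that projects to volume and depends continuously on $p$.

\subsection{The second Taylor coefficient}
\begin{proposition}\label{PrRemove}
Let $m\ge3$. The function $\lambda_j$ does not vanish identically on any nonempty $C^\infty$ open set of $(f,p)$ with uniform gaps.
\end{proposition}
\begin{proof}
\noindent\textbf{Step 1.} Suppose otherwise, and choose $(f,p)$ in this set with $f$ good. By Proposition \ref{PrGap}, uniform gaps hold on the closed segment from $p$ to $p^0$. By compactness, this persists when $g_0:=f_3$ is replaced by any $g$ in a $C^\infty$ neighborhood $\mathcal O$ of $g_0$. After shrinking $\mathcal O$, analytic continuation of \eqref{Analytic} shows that $\lambda_j=0$ for all $g\in\mathcal O$ and all weights near $p^0$.

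Let $P=P_{p^0}$, let $\cG=(1-P)^{-1}$, and let $\eta$ be the stationary measure for $p^0$ found above. Let $\Psi$ be a function representing $\cG\varphi_{p^0}$. None of these depends on $g$. Put
\[\psi_g=\varphi_g+T_g\Psi-\Psi,\qquad\text{so that}\qquad\psi_{g\circ g'}=T_{g'}\psi_g+\psi_{g'}.\]

Give weight $\eps$ to $g$ and weights $(1-\eps)/2$ to $f_1$ and $f_2$, and let $\eta_\eps$ be the corresponding stationary measure. The function $\varphi_{p^0}+P\Psi-\Psi$ depends only on the base point, and its integral is $\lambda_j(f,p^0)=0$. So the exponent for these weights is $\eps\eta_\eps(\psi_g)$. Hence $\eta_\eps(\psi_g)=0$ for small $\eps\ge0$. Stationarity also gives
\[\eta_\eps(\psi_g)-\eta(\psi_g)=\eps\,\eta_\eps\big((T_g-P)\cG\psi_g\big).\]
Dividing by $\eps$ and letting $\eps\to0$, we find that $\eta((T_g-1)\cG\psi_g)=0$ for all $g\in\mathcal O$.

Perturbations of $g_0$ on disjoint sets change $T_g$ and $\psi_g$ additively. So if $g$ and $g'$ are close to $g_0$ and differ from it on disjoint sets, a mixed difference gives
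\begin{equation}\label{Polar}
\eta\big((T_g-T_{g_0})\cG(\psi_{g'}-\psi_{g_0})\big)+\eta\big((T_{g'}-T_{g_0})\cG(\psi_g-\psi_{g_0})\big)=0 .
\end{equation}

\noindent\textbf{Step 2.} We now choose the two sets and regularize \eqref{Polar}. A nontrivial element of $F_m$ has infinitely many pairwise noncommuting conjugates. Their fixed sets are disjoint, since $f$ is good, and have equal volume. So they are null, and almost every point has trivial stabilizer.

Volume has simple spectrum for $p^0$. We can therefore choose a point $y$ with trivial stabilizer, and words $w_n$ in $f_1,f_2$, such that all ratios of consecutive singular values of $D_yf_{w_n}$ tend to infinity. Passing to a subsequence, and appending one letter if necessary, we arrange that $f_{w_n}y\to y_\infty\ne g_0^{-1}y$. Choose disjoint small balls $O\ni g_0^{-1}y$ and $O'\ni y_\infty$.

Let $k$ be a small random bump of the kind used in Section \ref{ScRandom}. It is supported in $g_0(O)$, and near $y$ it is an affine map with a smooth law concentrated near the identity. Let $k'$ be an independent such bump at $y_\infty$, supported in $O'$. The affine group acts transitively on pairs (point, flag). Hence the kernel of $\cS=\E T_k$ is smooth wherever one of its two variables lies over a small fixed neighborhood of $y$. The same holds for $\cS'=\E T_{k'}$ near $y_\infty$.

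Let $h$ and $h'$ be small and supported near $y$ and $y_\infty$ respectively. Apply \eqref{Polar} to $g=h\circ k\circ g_0$ and $g'=g_0\circ k'\circ h'$. Take the mixed difference in $(h,h')$ with respect to the identity, and average over $k$ and $k'$. We obtain
\begin{equation}\label{Smooth}
\bar\eta\big((T_h-1)\cG\bar\psi_{h'}\big)+\eta\big((T_{h'}-1)\cS'T_{g_0}\cG T_{g_0}\cS\psi_h\big)=0,
\end{equation}
where
\[\bar\eta=\eta T_{g_0}\cS,\qquad\bar\psi_{h'}=\varphi_{h'}+(T_{h'}-1)\bar\Psi,\qquad\bar\Psi=\E\varphi_{g_0\circ k'}+\cS'T_{g_0}\Psi .\]
The measure $\bar\eta$ projects to volume and is smooth over a neighborhood of $y$. Let $\bar\eta_y$ be its conditional measure at $y$. The function $\bar\Psi$ is smooth over a neighborhood of $y_\infty$.

\noindent\textbf{Step 3.} Next we isolate a single word. Fix a large $n$, and put $y'=f_{w_n}y$ and $W=D_yf_{w_n}$. For $A\in\mathrm{SL}(T_yM)$ define
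\[\Gamma_n(A)=\int\left[\varphi(WA,u)+\bar\Psi(y',WAu)\right]d\bar\eta_y(u).\]
Let $X$ be a compactly supported divergence free field on $\R^d$, and let $X'=W_*X$. In volume preserving charts centered at $y$ and $y'$, let $h$ and $h'$ be the time $a$ maps of $\delta X(\cdot/\delta)$ and $\delta X'(\cdot/\delta)$. For each small $\delta$, \eqref{Smooth} holds once $a$ is small enough. Uniformly in $\delta$, the lifts of $h$ and $h'$ move points of $\cF$ by $O(a)$ and have Jacobian $1+O(a)$. They are supported over sets of volume $O(\delta^d)$.

We first show that the second term of \eqref{Smooth} is $O(a^2\delta^{2d})$. Moving $T_h$ onto the smooth kernel of $\cS$, we see that $\cS\psi_h$ is $O(a\delta^d)$ in $\cB$. So $T_{g_0}\cG T_{g_0}\cS\psi_h$ has a representative of size $O(a\delta^d)$. Applying $\cS'$ gives the same bound in $C^1$ near $y'$. Finally, $\eta\circ(T_{h'}-1)$ contributes another factor $O(a\delta^d)$.

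In the first term, expand $\cG=\sum_w2^{-|w|}T_{f_w}$. The signed measure $\bar\eta\circ(T_h-1)$ has density $O(a)$, lives over a set of volume $O(\delta^d)$, and has zero mass on each fiber. The function $\bar\psi_{h'}$ is $O(a)$ in $\cB$. By \eqref{Contract}, the words longer than $N$ contribute $O(a^2\delta^de^{-cN})$. The points $f_wy$ are distinct, so for small $\delta$ the only shorter word that contributes is $w_n$.

Divide by $a^2\delta^d$, and let $a\to0$, then $\delta\to0$, then $N\to\infty$. The rescaled contribution of $w_n$ must tend to zero. We compute its limit by differentiating the smooth density of $\bar\eta$ along $h$ and the smooth function $\bar\Psi$ along $h'$. The displacements in the base are $O(\delta)$ and disappear. At the rescaled point $z\in\R^d$, the two fields act on flags through $Z=DX(z)$ and $WZW^{-1}$. By the cocycle identity for $\varphi$, the limiting integrand is $\partial_s\partial_t\Gamma_n(e^{(s+t)Z})$ at $s=t=0$. Hence
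\[\int_{\R^d}Q(DX(z))\,dz=0,\qquad\text{where}\quad Q(Z)=\frac{d^2}{dt^2}\Big|_{t=0}\Gamma_n(e^{tZ}).\]

Here $Q$ is a quadratic form. Take for $X$ a sinusoidal shear, cut off through its potential, and let its frequency tend to infinity. We conclude that $Q(Z)=0$ for every nilpotent $Z$ of rank one.

We may also compose $k$ on the left with a small diffeomorphism supported in $g_0(O)$ that fixes $y$ and has derivative $A$ there. This replaces $\bar\eta_y$ by $A_*\bar\eta_y$, and $\Gamma_n(e^{tZ})$ by $\Gamma_n(e^{tZ}A)$ up to a constant. So on a neighborhood of the identity that does not depend on $n$, the function $\Gamma_n$ is affine along every curve $t\mapsto e^{tZ}A$ with $Z$ nilpotent of rank one.

\noindent\textbf{Step 4.} Choose a basis $(Z_i)$ of $\mathfrak{sl}_d$ consisting of rank one nilpotents, and use the local coordinates $t\mapsto\prod_i(1+t_iZ_i)$. By Step 3, each $\Gamma_n$ is affine in each $t_i$ separately.

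Pass to a subsequence along which the singular bases of $D_yf_{w_n}$ converge. Let $e_1,\dots,e_d$ be the limiting basis of $T_yM$, ordered by decreasing singular value, and put $\omega_i=e_1^*\wedge\dots\wedge e_i^*$. For almost every $u$, the flags $D_yf_{w_n}Au$ converge to a flag that depends on neither $A$ nor $u$. Since $\bar\eta_y$ has bounded density, the logarithmic singularities are uniformly integrable. So, after subtracting constants, $\Gamma_n$ converges pointwise to
\[\Gamma(A)=\int\ln\frac{|\omega_j(Au_j)|}{|\omega_{j-1}(Au_{j-1})|}\,d\bar\eta_y(u),\]
where $u_i$ is identified with a unit $i$-vector. Therefore $\Gamma$ is a polynomial in $t$.

Let $A_r$ multiply $e_j$ by $r$ and $e_{j+1}$ by $1/r$, and fix the other basis vectors. The coordinates of $A_r$ are algebraic functions of $r$ near $r=1$, so $\Gamma(A_r)$ is algebraic too. But $\Gamma(A_r)=\Gamma(1)+\ln r$. This contradiction completes the proof.
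\end{proof}

\section{Back to the introduction}
\begin{proof}[Proof of Theorem \ref{ThSimple} and Corollary \ref{CrSymp}]
All ergodic invariant measures of a good tuple are Zariski dense. Let $\mathcal U$ be the union of the neighborhoods of good tuples given by Proposition \ref{PrOpen}. Density follows from Proposition \ref{PrGood}. Since $\mathcal U$ is open, we may truncate the perturbations to finitely many bumps, which are Hamiltonian in the symplectic case.

If $\Omega$ is symplectic, then $\lambda_i=-\lambda_{d+1-i}$. The same holds for an invariant measure when $\mu$ is symmetric, because the forward and backward processes have the same law. For even $d$, a zero exponent would then be a multiple exponent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThGap}]
Condition \eqref{Gap} is $C^1$ open by compactness. It is $C^\infty$ dense by Propositions \ref{PrGood} and \ref{PrGap}.
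\end{proof}

\begin{proof}[Proof of Theorem \ref{ThHyp}]
By the same propositions, the set of $(f,p)$ with uniform gaps is open and dense. On this set volume is ergodic, its exponents are distinct and continuous, and $\lambda_d<0$. By Proposition \ref{PrRemove}, the zero set of each remaining $\lambda_j$ has empty interior. Removing these finitely many relatively closed sets proves the theorem.
\end{proof}

\end{document}
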